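# Facility Location and Minimum Spanning Trees of High-Dimensional Points in Turnstile Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

We study two basic quantities of a set of $n$ points in $[\Delta]^d$: the optimal cost of uniform facility location, and the weight of a minimum spanning tree. The points arrive in a one-pass stream of insertions and deletions. It has been open whether either quantity can be estimated within a constant factor in $\mathrm{poly}(d\log(n\Delta))$ space. We show that neither can, and we determine the space–approximation tradeoff up to the constant in the exponent.

For every $\ell_p$ norm with $1\le p\le 2$, a $c$-approximation to either quantity requires $n^{\Omega(1/c^p)}/\mathrm{poly}(c)$ bits, even on streams of length $O(n^2)$. Conversely, an $O(c)$-approximation is possible with $n^{O(1/c^p)}\,\mathrm{poly}(d\log(n\Delta))$ bits. In Euclidean space, the previous exponents were $O(1/c)$ for facility location and $\tilde O(1/\sqrt c)$ for spanning trees. It follows that the best Euclidean approximation factor in polylogarithmic space is $\Theta(\sqrt{\log n/\log\log n})$ for both problems.

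## 1 Introduction

Uniform Facility Location (FL) and Minimum Spanning Tree (MST) are two of the problems with which Indyk [Ind04] began the study of dynamic geometric streams. In the plane, both costs admit a $(1+\epsilon)$-approximation in polylogarithmic space [FIS08, CLMS13]. These algorithms inspect every grid cell near a sampled point, which takes space exponential in the dimension.

**Streaming Model.** In a turnstile stream, each update inserts a point or deletes an earlier one. The algorithm reads the updates once and then estimates the cost of the surviving points. For high-dimensional data, the natural space budget is $\mathrm{poly}(d\log(n\Delta))$.

Within this budget, the best known factors are $\tilde O(\log n)$ for MST [CJLW22] and $O(d/\log d)$ for FL [CFJKVY22]. Constant factors are known with $n^{\epsilon}$ space [CCJLW23, CFJKVY22]. The lower bounds in those two papers apply only to factors below $1.10$ and $1.085$, respectively. This leaves the following question.

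> *Is polynomial space necessary for a constant-factor approximation in one pass?*

| Problem | Previous upper bound | Previous polynomial lower bound | Our upper bound | Our lower bound |
|---|---|---|---|---|
| FL in $\ell_2$ | $n^{O(1/c)}$ [CFJKVY22] | only for $c<1.085$ | $n^{O(1/c^2)}$, Thm B.1 | $n^{\Omega(1/c^2)}$, Thm D.1 |
| MST in $\ell_2$ | $n^{\tilde O(1/\sqrt c)}$ [CCJLW23] | only for $c$ near $1$ | $n^{O(1/c^2)}$, Thm C.1 | $n^{\Omega(1/c^2)}$, Thm D.1 |
| MST in $\ell_1$ | $n^{\tilde O(1/\sqrt c)}$ [CCJLW23] | only for $c$ near $1$ | $n^{O(1/c)}$, Thm C.1 | $n^{\Omega(1/c)}$, Thm D.1 |

*Table 1: One-pass turnstile space for an $O(c)$-approximation. Factors polynomial in $c$, $d$ and $\log(n\Delta)$ are omitted.*

### 1.1 Our Contributions

We answer the question affirmatively and give matching algorithms. We start from two ideas that Bakshi, Chepurko and Woodruff [BCW19] use for independent sets of intervals and disks.

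Their algorithm samples cells before seeing the input, with one rate for each weight class. The rate is proportional to the weight divided by a guess of the optimum. Their lower bound uses deletions as in Augmented Indexing, so that the algorithm cannot tell which insertions will matter. We carry both ideas to high dimension.

1. **Facility Location.** We give an $O(c)$-approximation in $n^{O(1/c^p)}\mathrm{poly}(d\log(n\Delta))$ space.

2. **Minimum Spanning Tree.** We obtain the same guarantee for MST. The main step shows that it suffices to count components with sparse surroundings.

3. **Lower Bounds.** A $c$-approximation to either cost requires $n^{\Omega(1/c^p)}/\mathrm{poly}(c)$ bits. FL has a two-pass constant-factor algorithm in $\mathrm{poly}(d\log\Delta)$ space [CFJKVY22], so this separates one pass from two at every constant factor.

When $d$ and $\log\Delta$ are polylogarithmic in $n$, the best factor achievable in polylogarithmic space is therefore $\Theta((\log n/\log\log n)^{1/p})$. The MST results also apply to the costs of the optimal traveling salesman tour and Steiner tree, which are within a factor $2$ of MST. Our results concern space only, and we do not optimize update time.

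## 2 Related Work

The closest lower bounds concern the diameter. Khanna, Padaki, Singal and Waingarten [KPSW25] prove a polynomial bound for general metrics. Padaki, Singal and Waingarten [PSW26] prove one for Euclidean space, and list the earlier tradeoffs in Table 1 as the state of the art.

Turnstile lower bounds often pass through a reduction to linear sketches [LNW14]; see [PSW26] for versions that apply to streams of polynomial length. We use deletions directly, as do [BCW19] and Dark and Konrad [DK20]. Our proof also borrows three classical ideas:

- matching moments to hide a support size [RRSS09];
- Lindeberg replacement combined with hypercontractivity [MOO10];
- hypercontractivity as an obstacle to locality-sensitive hashing [MNP07].

On the algorithmic side, the radii that we use for FL come from [MP03, BCIS05], and were used in streams by [CFJKVY22]. Estimating MST by counting components is due to [CRT05, FIS08]. Chen et al. [CCJLW23] explore components locally in high dimension and stop near dense regions. Our random cells are a variant of asymmetric locality-sensitive filters [ALRW17, Chr17], built from random Fourier features [RR07].

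## 3 Notation and Problem Definitions

Fix $p\in[1,2]$ and write $\|\cdot\|$ for the $\ell_p$ norm. Let $X\subseteq[\Delta]^d$ be the multiset that remains at the end of the stream. It is nonempty and has at most $n$ points, where $n$ is known. Let $B(x,r)$ be the multiset of points of $X$ within distance $r$ of $x$.

**Definition 3.1 (Facility Location).** Given an opening cost $f$, let
$$\mathrm{OPT}=\min_{Z\subseteq\mathbb R^d}\Big(f|Z|+\sum_{x\in X}\min_{z\in Z}\|x-z\|\Big).$$

We assume $1\le f\le nd\Delta$. Below this range the problem is counting distinct points, and above it $\mathrm{OPT}\le 2f$.

**Definition 3.2 (Minimum Spanning Tree).** Let $W$ be the minimum total length of a tree on $X$.

A *$c$-approximation* to a value $v$ is an output that lies in $[v,cv]$ with probability at least $2/3$. Our lower bounds allow the algorithm free access to random bits. Information is measured in nats, and $\mathrm{TV}$ denotes total variation distance.

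We use Hoeffding's and Pinsker's inequalities, and the following standard tools.

- **Bennett's inequality** [BLM13]. Let $S$ be a sum of independent mean-zero variables, each bounded by $M$ in absolute value, with total variance at most $V$. Then $\Pr[S\ge t]\le (eV/(Mt))^{t/M}$.
- **Hypercontractivity** [O'D14]. On the uniform cube $\{0,1\}^d$, let $\mathsf T_\rho h(z)$ be the mean of $h$ after each bit of $z$ is flipped with probability $(1-\rho)/2$. If $1\le q\le3$ and $\rho^2\le(q-1)/2$, then $\|\mathsf T_\rho h\|_{L^3}\le\|h\|_{L^q}$.
- **Sparse recovery and $\ell_0$ estimation** (see [KNW10, BCW19]). A linear sketch of $\tilde O(Q)$ bits recovers a vector with at most $Q$ nonzero entries, and otherwise reports failure. A sketch of $\tilde O(1)$ bits estimates the number of nonzero entries within a factor $2$. The hidden factors are polylogarithmic in the dimension, the entries and the inverse error probability.

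## 4 Technical Overview

### 4.1 Facility Location

**Theorem 4.1 (Theorem B.1, informal).** *FL has a turnstile $O(c)$-approximation in $n^{O(1/c^p)}\mathrm{poly}(d\log(n\Delta))$ space.*

Scale distances so that $f=1$. Up to constants, OPT is the sum, over powers of two $r$, of $r$ times the number of points with at most $1/r$ neighbors within distance $r$.

**A naïve attempt.** We could sample cells of diameter $cr$ and count the points in each. In high dimension, however, a typical point lies near the boundary of its cell, and most of its neighbors fall outside. Insisting that a cell contain all the neighbors of a point leads to the known $n^{O(1/c)}$ bound.

**A refined attempt.** A cell only needs to contain *most* of the neighbors. We use a random cell with an inner core, and call the points in the core *anchors*. Each neighbor of an anchor is likely to lie in the cell, and the cell is only $n^{O(1/c^p)}$ times larger than its core. We count the anchors of lightly populated cells and rescale.

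Cell populations vary widely. As in [BCW19], we divide them into weight classes and sample each class at a rate proportional to its weight.

### 4.2 Minimum Spanning Tree

**Theorem 4.2 (Theorem C.1, informal).** *The same guarantee holds for MST.*

The weight $W$ is within a constant factor of the sum, over scales $t$, of $t$ times the number of components at distance threshold $t$. Sparse recovery inside a random cell reveals a whole component, provided that its surroundings are sparse.

A component with dense surroundings soon merges into a very large component, and there are few of those. We charge its contribution up to that merge to its own tree edges. This loses a factor $O(c)$.

### 4.3 Lower Bounds

**Theorem 4.3 (Theorem D.1, informal).** *A $c$-approximation to FL or MST requires $n^{\Omega(1/c^p)}/\mathrm{poly}(c)$ bits.*

We divide the input among several players. Each player inserts her set among many decoy sets, and all decoys are deleted at the end. The memory she passes on is then almost independent of her true set. This lets us treat the players as if they spoke simultaneously.

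In one hard distribution, almost all points lie in small clusters. In the other, a few points lie in large clusters and the rest are isolated. Any two players see the same joint distribution in both cases, so three players must attend to the same cluster. Hypercontractivity shows that they cannot coordinate on this using noisy copies of its center.

# Appendix

## A Random Cells with a Margin

For the upper bounds we may assume $10\le c\le\log n$. For a large absolute constant $C_0$, put
$$D=\big\lceil C_0\big(\ln n+c^p\ln(cd\log 2\Delta)\big)\big\rceil,\qquad \ell=D/c^p.$$
Then $\ell\ge8$ and $e^{\ell}=n^{O(1/c^p)}\mathrm{poly}(cd\log 2\Delta)$.

**Lemma A.1.** *There are numbers $\tau,g,\hat g$ with the following property. For every radius $r>0$ there is a random function $F:\mathbb R^d\to\mathbb R$ such that, for all $x,y$:*

1. *$\Pr[F(x)\ge\tau+2\ell]=g$ and $\Pr[F(x)\ge\tau]=\hat g$, where $e^{-2D}\le g\le\hat g\le\min(e^{20\ell}g,\;e^{-D/8})$.*
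2. *$\Pr[F(y)<F(x)-\ell\mid F(x)]\le(6\|x-y\|/r)^{\ell/4}$.*
3. *If $\|x-y\|\ge2cr$, then $\Pr[F(y)\ge\tau\mid F(x)]\le e^{-D/32}$.*

*Proof.* Let $\omega_1,\dots,\omega_D$ have independent symmetric $p$-stable coordinates, scaled so that $\mathbb E\cos\langle\omega_k,v\rangle=\exp(-\|v\|^p/(cr)^p)$. With independent uniform phases $\phi_k$, set
$$F(x)=\sum_{k=1}^D\cos(\langle\omega_k,x\rangle+\phi_k).$$

The tail $\Phi(t)=\Pr[F(x)\ge t]$ depends on neither $x$ nor $r$. Hoeffding's inequality gives $\Phi(D/2)\le e^{-D/8}$. Each cosine exceeds $0.9$ with probability more than $e^{-2}$, so $\Phi(0.9D)\ge e^{-2D}$.

The interval $[D/2,0.9D]$ contains at least $c^p/10$ consecutive subintervals of length $2\ell$. On one of them, $\Phi$ falls by a factor of at most $e^{20\ell}$. Let $\tau$ be its left endpoint. This proves (1).

Next, condition on the angles $\langle\omega_k,x\rangle+\phi_k$ modulo $2\pi$. They determine $F(x)$ and are independent of the $\omega_k$. Then $F(y)$ is a sum of independent terms in $[-1,1]$. Its mean is $\chi F(x)$, where $\chi=\exp(-\|x-y\|^p/(cr)^p)$. Each term has variance at most
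$$\mathbb E\,|e^{i\langle\omega_k,y-x\rangle}-1|^2=2(1-\chi).$$

For (2), we may assume $u=\|x-y\|/r\le1/6$. Then $(1-\chi)D\le\ell u$. So the mean of $F(y)$ is at least $F(x)-\ell/2$, and its variance is at most $2\ell u$. Bennett's inequality with $M=2$ and $t=\ell/2$ gives the bound $(2eu)^{\ell/4}$.

For (3), the mean is at most $e^{-2}D\le D/4$, while $\tau\ge D/2$. Apply Hoeffding's inequality. ∎

We call $F$ a *filter of radius $r$*. A point $x$ is a *member* if $F(x)\ge\tau+\ell$, and an *anchor* if $F(x)\ge\tau+2\ell$. A *bucket of size $J$* is a list of $J$ pairwise independent filters.

**Storing a bucket.** We use $e^{O(D)}$ filters in total, and the output depends on their values at no more than $n$ points each. A value lies within $\eta$ of a given threshold with probability $O(\sqrt\eta)$, since this already holds for a single cosine. Truncating the underlying random reals to $\mathrm{poly}(D,\log(nd\Delta))$ bits therefore changes no relevant comparison, except with negligible probability.

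The truncated seeds of a bucket come from one pairwise independent hash function. For the analysis, extend each seed by independent low-order bits. A bucket thus takes $\mathrm{poly}(d\log(n\Delta))$ bits. The numbers $\tau,g,\hat g$ do not depend on the input and are fixed in advance.

## B Facility Location in Turnstile Streams

**Theorem B.1.** *Let $p\in[1,2]$ and $c\ge1$. There is a one-pass turnstile algorithm with the following guarantees:*

1. *With probability at least $9/10$, its output lies in $[\mathrm{OPT},\,O(c)\,\mathrm{OPT}]$.*
2. *It uses $n^{O(1/c^p)}\mathrm{poly}(d\log(n\Delta))$ bits.*

Scale distances so that $f=1$. Then $1\le\mathrm{OPT}\le n$. For $x\in X$, let
$$r_x=\min\{r: r|B(x,r)|\ge1\}\in[1/n,1].$$
The next lemma is essentially due to [MP03, BCIS05].

**Lemma B.2.** $\mathrm{OPT}/4\le\sum_x r_x\le3\,\mathrm{OPT}$.

*Proof.* Process the points in increasing order of $r_x$. Open a facility at $x$ unless one is already open within distance $2r_x$. The connection cost is at most $2\sum_x r_x$.

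The balls $B(x,r_x)$ of the opened points are disjoint. Every $y$ in such a ball has $r_y>r_x/2$, since otherwise the facility serving $y$ would have prevented $x$ from opening. The radii in each ball therefore sum to at least $1/2$. So at most $2\sum_x r_x$ facilities are opened, which proves the first inequality.

Now consider an optimal cluster with $m$ points, at distances $d_x$ from its facility, with mean distance $a$. At least half of these points are within $2a$ of the facility. Hence $r_x\le d_x+2a+2/m$, and the radii in the cluster sum to at most $3ma+2$. ∎

The *scales* are the powers of two in $[1/(4cn),1]$. Let $h$ be their number. For a filter of radius $r$, let $a_r$ and $m_r$ count the anchors and members in $X$, with multiplicity.

**Lemma B.3.** *The following hold, with sums taken over all scales.*

1. $\sum_r \frac rg\,\mathbb E[a_r\mathbf 1(m_r\le1/r)]\ge\mathrm{OPT}/(32c)$.
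2. $\sum_r \frac rg\,\mathbb E[a_r\mathbf 1(m_r\le4/r)]\le102\,\mathrm{OPT}$.
3. $\mathbb E\min(m_r,1/r)\le6\hat g\,\mathrm{OPT}/r$ *for every scale $r$.*

*Proof.* For any event $E$, we have $\mathbb E[a_r\mathbf 1_E]/g=\sum_x\Pr[E\mid x\text{ is an anchor}]$.

(1) Given $x$, take the scale $r\in[r_x/(4c),r_x/(2c))$. Then $|B(x,2cr)|\le1/r$. If $x$ is an anchor, Lemma A.1(3) shows that all members lie in this ball with probability at least $1-ne^{-D/32}\ge1/2$. So $x$ contributes at least $r_x/(8c)$. Apply Lemma B.2.

(2) For a given $x$, the scales $r<8r_x$ contribute at most $16r_x$. If $r\ge8r_x$, then $|B(x,r_x)|\ge8/r$. The event $m_r\le4/r$ then requires at least half of this ball to be non-members. By Lemma A.1(2) and Markov's inequality, this has conditional probability at most $72(r_x/r)^2$. These scales contribute at most $18r_x$. Apply Lemma B.2.

(3) Let $z_x$ be the optimal facility serving $x$. Either some optimal facility $z$ has $F(z)\ge\tau$, or every member $x$ has $F(z_x)<F(x)-\ell$. Hence
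$$\min(m_r,1/r)\le\tfrac1r\#\{z:F(z)\ge\tau\}+\#\{\text{members }x:F(z_x)<F(x)-\ell\}.$$
In expectation, each facility contributes $\hat g/r$. By Lemma A.1(2), each point contributes at most $6\hat g\|x-z_x\|/r$. ∎

> **Algorithm 1: Facility Location Turnstile Sampling.**
>
> **Input:** a turnstile stream. Let $\beta=1/(24h)$.
>
> 1. Consider each guess $G\in[1,2n]$, each scale $r$, and each weight class $w\in[1,1/r]$. Both $G$ and $w$ are powers of two.
> 2. Before the stream, draw a bucket of $J=\lfloor\beta wr/(\hat gG)\rfloor$ filters of radius $r$.
> 3. Maintain two counters, $\bar a$ and $\bar m$: the numbers of anchors and of members, summed over the bucket's filters.
> 4. At the end, set $Z_{r,w}=\bar a\,\mathbf 1(w\le\bar m\le4w)/(Jg)$.
> 5. Let $Y_G$ be the average of $\sum_{r,w}rZ_{r,w}$ over $e^{40\ell}\mathrm{poly}(c\log n)$ independent parallel repetitions.
>
> **Output:** the largest $G$ with $Y_G\ge G/(200c)$.

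We have $J\ge1$ because $\hat g\le e^{-D/8}\le n^{-10}$.

**Lemma B.4.** *If $G\ge\mathrm{OPT}$, then $\mathrm{OPT}/(64c)\le\mathbb EY_G\le408\,\mathrm{OPT}$.*

*Proof.* Condition on one filter of a bucket. Suppose the other filters have at least $w/2$ members in total. Since $w/2\le 1/r$, their values $\min(m_r,1/r)$ then also sum to at least $w/2$. By pairwise independence, Lemma B.3(3) and Markov's inequality, this has probability at most
$$12J\hat g\,\mathrm{OPT}/(rw)\le12\beta.$$
It follows that
$$g\,\mathbb EZ_{r,w}\ge\tfrac12\,\mathbb E[a_r\mathbf 1(w\le m_r<2w)],$$
$$g\,\mathbb EZ_{r,w}\le\mathbb E[a_r\mathbf 1(w/2<m_r\le4w)]+12\beta\,\mathbb E[a_r\mathbf 1(m_r\le4/r)].$$

There are at most $h$ classes, and each value of $m_r$ lies in at most three of the intervals $(w/2,4w]$. Summing over $w$ gives
$$\tfrac12\,\mathbb E[a_r\mathbf 1(m_r\le1/r)]\le g\sum_w\mathbb EZ_{r,w}\le4\,\mathbb E[a_r\mathbf 1(m_r\le4/r)].$$
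Now apply parts (1) and (2) of Lemma B.3. ∎

*Proof of Theorem B.1.* We always have $0\le rZ_{r,w}\le4wr/(Jg)\le8e^{20\ell}G/\beta$. By Hoeffding's inequality, with probability at least $0.99$, every $Y_G$ is within $G/(400c)$ of its mean.

By Lemma B.4, the guess in $[\mathrm{OPT},2\,\mathrm{OPT})$ then passes the test. Every guess above $400\cdot408\,c\,\mathrm{OPT}$ fails it. The algorithm stores $e^{40\ell}\mathrm{poly}(c\log n)$ buckets with two counters each. ∎

## C Minimum Spanning Trees in Turnstile Streams

**Theorem C.1.** *Let $p\in[1,2]$ and $c\ge1$. There is a one-pass turnstile algorithm with the following guarantees:*

1. *With probability at least $9/10$, its output lies in $[W,\,O(c)W]$.*
2. *It uses $n^{O(1/c^p)}\mathrm{poly}(d\log(n\Delta))$ bits.*

Let $\kappa=128c$. In this section, the *scales* are the powers of two in $[1/(4\kappa),8d\Delta]$, and $H$ is their number. Put
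$$A=3200d^2H,\qquad\Lambda=100\kappa H,\qquad\Gamma=20\kappa\Lambda,\qquad Q=\lceil100H^2\Gamma^2A\rceil.$$

At each scale $t$, impose a randomly shifted grid of side $t/(16d)$. Let $V_t$ be the set of centers of nonempty grid cells. Moving a point to its cell center displaces it by at most $t/32$.

A tree edge $e$ has its endpoints in different cells with probability at most $16d^2\|e\|/t$. Hence $\mathbb E\sum_t t(|V_t|-1)\le16d^2HW$. With probability at least $0.99$,
$$t|V_t|\le AW\quad\text{whenever }|V_t|\ge2.\tag{1}$$
We fix grids that satisfy (1).

### C.1 Components with Sparse Surroundings

Join two points of $X$ if their distance is at most $t$. A *node* is a pair $(C,t)$, where $C\ne X$ is a component of this graph. Its *weight* is $t$, and its *extent* is $\rho(C,t)=\max(\operatorname{diam}C,t)$. Its children are the nodes $(C',t/2)$ with $C'\subseteq C$.

A node is *visible* if the points within distance $\kappa\rho(C,t)$ of $C$ occupy at most $Q$ cells of the scale-$t$ grid. All nodes at the smallest scale are visible. Let $\mathrm{VIS}$ be the total weight of the visible nodes.

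**Lemma C.2.** $\mathrm{VIS}\ge W/(13\kappa)$.

*Proof.* Fix a minimum spanning tree on the distinct points. Its edges with length in $(t,2t]$ form a forest on the components at threshold $t$. Root this forest and assign each edge to its child endpoint.

In this way, distinct edges are assigned to distinct nodes. An edge assigned to $(C,t)$ touches $C$ and has length at most $2t$. The total weight of all nodes is therefore at least $W/2$.

*Long and heavy nodes.* Call $(C,t)$ *long* if $\operatorname{diam}C>\Lambda t$. At any one scale, the diameters sum to at most $W$. So long nodes have total weight at most $HW/\Lambda=W/(100\kappa)$.

Call $(C',t')$ *heavy* if $C'$ meets more than $Q$ cells of the scale-$t$ grid, for some scale $t\in[t'/\Gamma^2,t']$. For fixed $t$ and $t'$, there are at most $|V_t|/Q$ such nodes. By (1), heavy nodes have total weight at most $H^2\Gamma^2AW/Q\le W/100$.

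*Crowded nodes.* Call a node *crowded* if it is neither visible nor long. Call a crowded node $(C,t)$ *primary* if it has no crowded proper descendant at a scale of at least $t/\Gamma$.

Let $(C',t')$ be crowded and not heavy. Consider its crowded descendants, itself included, at scales of at least $t'/\Gamma^2$. Let $(C,t)$ be one of smallest scale.

If $t'\ge\kappa\rho(C,t)$, then $C'$ contains every point within $\kappa\rho(C,t)$ of $C$, which makes it heavy. So $t'<\kappa\rho(C,t)\le\Gamma t$. Hence $t/\Gamma>t'/\Gamma^2$, and $(C,t)$ is primary by the minimality of $t$.

For a fixed $(C,t)$, the scales $t'<\kappa\rho(C,t)$ sum to at most $2\kappa\rho(C,t)$. The crowded nodes that are not heavy therefore have total weight at most
$$2\kappa\sum_{\text{primary }(C,t)}\rho(C,t).\tag{2}$$

*Zones.* At scale $t$, choose one point from each crowded node. Take a maximal subset of these points with pairwise distances greater than $4\kappa\Lambda t$. Each selected point has more than $Q$ cells occupied by points within distance $(\kappa+1)\Lambda t$ of it, and these sets of cells are disjoint. So at most $|V_t|/Q$ points are selected.

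A *zone of scale $t$* is the ball in $\mathbb R^d$ of radius $5\kappa\Lambda t$ around a selected point. Every crowded node of scale $t$, together with its $2t$-neighborhood, lies in one such zone. A zone has diameter $\Gamma t/2$. By (1), the diameters of all zones sum to at most $H\Gamma AW/(2Q)$.

*Bounding the extents.* Fix a primary node $(C,t)$. Call a proper descendant *free* if it is not crowded and no crowded node lies strictly between it and $(C,t)$.

View the tree edges inside $C$ as segments. Their union is connected, and each is assigned to a proper descendant of $(C,t)$. If an edge is not assigned to a free node, then it touches a crowded descendant of some scale $t''<t/\Gamma$ and has length at most $2t''$. It therefore lies in a zone of scale $t''$ that meets $C$.

Let $x_0$ be an endpoint of a diameter of $C$. The map $y\mapsto\|y-x_0\|$ is $1$-Lipschitz, and the image of the segments covers $[0,\operatorname{diam}C]$. Also, every child of $(C,t)$ is free and has weight $t/2$. Consequently,
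$$\rho(C,t)\le2\,(\text{weight of its free nodes})+\sum_{\substack{\text{zones }Z\text{ of scale}<t/\Gamma\\ Z\cap C\neq\emptyset}}\operatorname{diam}Z.$$

A node is free for at most one primary node, and every free node is visible or long. A zone in this sum has diameter less than $t$, so it meets only one component at threshold $t$. Each zone is thus counted at most $H$ times. We obtain
$$\sum_{\text{primary}}\rho(C,t)\le2\,\mathrm{VIS}+\frac{W}{50\kappa}+\frac{W}{200\Gamma}.$$

Combining this with (2) and the bounds for long and heavy nodes gives $W/2\le5\kappa\,\mathrm{VIS}+W/10$. ∎

### C.2 Counting Visible Components

Let $\mathcal G_t$ be the graph on $V_t$ that joins centers at distance at most $3t/4$. Viewed as sets of input points, its components are unions of components at threshold $t/2$. Each is contained in a component at threshold $t$.

Let $k_t$ be the number of components of $\mathcal G_t$ if this graph is disconnected, and $0$ otherwise. Then $k_t$ is at most twice the number of tree edges longer than $t/2$. Hence
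$$\sum_t t\,k_t\le8W.\tag{3}$$
For $S\subseteq V_t$, let $r(S)$ be the least power of two that is at least $\max(\operatorname{diam}S,t)$.

> **Algorithm 2: Spanning Tree Turnstile Sampling.**
>
> **Input:** a turnstile stream.
>
> 1. Maintain $|X|$, and an $\ell_0$ estimate of $|V_t|$ for each scale $t$.
> 2. For all scales $t\le r$ and all powers of two $J\le1/\hat g$, draw a bucket of $J$ filters of radius $24r$.
> 3. Run $Q$-sparse recovery on a vector indexed by pairs (filter, center of a scale-$t$ cell). The entry is the number of points in the cell if its center is a member of the filter, and $0$ otherwise.
> 4. At the end, use Step 1 to select $J$ with $J\hat g|V_t|\in[1/32,1/4]$. If recovery fails, set $Z_{t,r}=0$.
> 5. Otherwise, consider each filter and each of its anchors $v\in V_t$. Let $S'$ be the component of $v$ in the subgraph of $\mathcal G_t$ induced by that filter's members. Score $1/|S'|$ if $r(S')=r$ and $S'$ holds fewer than $|X|$ points. Let $Z_{t,r}$ be the total score divided by $Jg$.
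> 6. Let $Y$ be the average of $\sum_{t,r}tZ_{t,r}$ over $e^{40\ell}\mathrm{poly}(Q)$ independent parallel repetitions of Steps 2–5.
>
> **Output:** $40\kappa Y$.

**Lemma C.3.** *If the $\ell_0$ and recovery sketches make no errors, then $\mathrm{VIS}/2\le\mathbb EY\le9W$.*

*Proof.* Scales with $|V_t|=1$ contribute $0$. Fix any other scale $t$, a scale $r\ge t$, a filter, and a center $v\in V_t$. Condition on $v$ being an anchor. Let $S$ be the component of $v$ in $\mathcal G_t$.

Grow a connected set $U$ from $v$, one vertex at a time. Stop when $U=S$, or $|U|=Q+1$, or $\operatorname{diam}U>r$. All of $U$ lies within distance $2r$ of $v$. By Lemma A.1(2), every vertex of $U$ is a member, except with probability at most $\xi=(Q+1)2^{-\ell/4}$. For large $C_0$ we have $\xi\le1/(H^2A)$.

Suppose every vertex of $U$ is a member. If $|U|=Q+1$, recovery fails. If $\operatorname{diam}U>r$, then $v$ scores nothing. In the remaining case, $S'=S$. So the expected score of $v$ is at most
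$$\xi+\mathbf 1\big(r(S)=r,\ S\ne V_t\big)/|S|.$$
Summing over $v$ and $r$ gives $\sum_r\mathbb EZ_{t,r}\le k_t+H\xi|V_t|$. The upper bound follows from (1) and (3).

For the lower bound, let $(C,t)$ be visible. Choose a component $S$ of $\mathcal G_t$ whose points lie in $C$, and let $r=r(S)$. Then $r\le\frac{17}{8}\rho(C,t)$. For $v\in S$, every center within $48cr$ of $v$ has its points within $\kappa\rho(C,t)$ of $C$. There are at most $Q$ such centers.

Given that $v$ is an anchor, the following hold together with probability at least $1-\xi-ne^{-D/32}-1/4\ge1/2$:

- Every vertex of $S$ is a member.
- No center beyond distance $48cr$ from $v$ is a member, by Lemma A.1(3).
- The other filters have no members, by pairwise independence and $J\hat g|V_t|\le1/4$.

In this event, recovery succeeds and $v$ scores $1/|S|$. So each visible node contributes at least $t/2$ to $\mathbb EY$. ∎

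*Proof of Theorem C.1.* By (1), we have $0\le tZ_{t,r}\le tQ/(Jg)\le32Qe^{20\ell}AW$. By Hoeffding's inequality, $|Y-\mathbb EY|\le W/(100\kappa)$ with probability at least $0.99$. Lemmas C.2 and C.3 then give $W/(40\kappa)\le Y\le10W$.

The algorithm keeps $e^{40\ell}\mathrm{poly}(Q,D)$ sketches, and we set their total error probability to $0.01$. This gives the stated space bound. ∎

## D Lower Bounds for Facility Location and Spanning Trees

**Theorem D.1.** *Let $p\in[1,2]$ and $c\ge1$. Put $T=\lceil200c\rceil$, $\theta=T^{-p}$ and $d=\lceil100T^p\ln n\rceil$. Any one-pass turnstile algorithm that $c$-approximates FL or MST for at most $n$ points of $\{0,1\}^d$ uses at least*
$$\frac{n^{\theta/2}}{12\,T^7}$$
*bits. This holds even for streams of length at most $2n^2$.*

We use $P=T^2$ players. Put $K=\lfloor n/(T^2(T+1))\rfloor$ and $N=KT$. If $K=0$, the bound is less than $1$. So we assume $K\ge1$, which gives $K\ge n/(3T^3)$. Let $R=d^{1/p}$ be the diameter of the cube, and set the opening cost to $f=R$.

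### D.1 The Hard Distributions

A *slot* gives each player $j$ a center $z_j\in\{0,1\}^d$ and a point $x_j$. The point is obtained by flipping each bit of $z_j$ independently with probability $\theta/2$. The centers are chosen in one of two ways.

- **Type 0.** Draw $T$ independent uniform centers. Each player picks one of them independently and uniformly.
- **Type 1.** With probability $1/T$, all players share one uniform center. Otherwise their centers are independent and uniform.

In both types, two given players share a center with probability $1/T$, and otherwise have independent centers. So **every pair $(x_j,x_{j'})$ has the same law in both types.**

For $b\in\{0,1\}$, the distribution $\mu_b$ draws $N$ independent slots of type $b$. Player $j$ receives an *unordered* multiset $S_j$. It consists of her $N$ slot points and $K$ private independent uniform points. Under both distributions, $S_j$ has the law $\nu$ of $N+K$ independent uniform points. The input is the multiset union of the $S_j$, and it has at most $n$ points.

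**Lemma D.2.** *Under $\mu_0$, both costs are at most $4NTR$ with probability at least $0.95$. Under $\mu_1$, both are at least $NT^2R/16$ with probability at least $0.95$.*

*Proof.* Under $\mu_0$, a Chernoff bound shows that every slot point is within Hamming distance $\theta d$ of its center, except with probability $ne^{-\theta d/6}$. This is $\ell_p$ distance $R/T$. There are at most $NT$ clusters, and $PK=NT$ private points.

Opening a facility at each center and each private point costs at most $3NTR$ in total. For a spanning tree, join each slot point to a representative of its cluster, at cost at most $2R/T$. Then join the representatives and private points by a path. The total is at most $4NTR$.

Under $\mu_1$, Markov's inequality shows that at least $N/2$ slots have independent centers, with probability at least $0.99$. These slots supply at least $NT^2/2$ independent uniform points. Except with probability $n^2e^{-d/8}$, they are pairwise at distance at least $R/4$.

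The open balls of radius $R/8$ around these points are disjoint. A spanning tree has length at least $R/8$ inside each ball. In an FL solution, each ball either contains a facility or has a center that pays at least $R/8$. ∎

Since $T>64c$, a $c$-approximation distinguishes the two cases. Thresholding its output gives acceptance probabilities that differ by at least $0.2$.

### D.2 From Deletions to Simultaneous Messages

A *channel* maps a multiset to a random message. It has *capacity at most $\sigma$* if the mutual information between input and message is at most $\sigma$ for every input distribution.

**Lemma D.3.** *Let $L=10^4P^2s$. Suppose an $s$-bit algorithm $c$-approximates either cost on streams of length at most $2Ln$. Then there are $P$ channels, each of capacity at most $\sigma=\ln(100P\,2^s)$, with the following property. When they are applied independently to $S_1,\dots,S_P$, the joint laws of the messages under $\mu_0$ and $\mu_1$ have total variation distance at least $0.15$.*

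*Proof.* Player $j$ picks a uniform index $i_j\in[L]$. She forms a list of $L$ multisets, with $S_j$ in position $i_j$ and independent *decoys* from $\nu$ in the other positions. Let $U_j$ consist of $i_j$ and the decoys, and let $\pi$ be its law.

Starting from memory state $M_{j-1}$, she inserts the $L$ multisets in turn, each in sorted order. She passes on the resulting state $M_j$. After the last player, all decoys are deleted.

Fix the algorithm's coins so that its advantage remains at least $0.2$. Its answer is now a function of $M_P$ and $U_1,\dots,U_P$.

Let $a_j(m'\mid m,S)$ be the probability, over $U_j$, that player $j$ with input $S$ turns state $m$ into $m'$. We can generate the experiment in a different order:

1. Draw the inputs $S_1,\dots,S_P$.
2. Draw $M_j\sim a_j(\cdot\mid M_{j-1},S_j)$ for $j=1,\dots,P$.
3. Draw the $U_j$ independently, each from $\pi$ conditioned on producing $M_j$ from $M_{j-1}$ and $S_j$.

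We now make two changes.

*First change.* In Step 3, if $a_j(M_j\mid M_{j-1},S_j)<2^{-s}/(100P)$, draw $U_j$ from $\pi$ without conditioning. There are $2^s$ states, so this alters the experiment by at most $0.01$ in total variation.

For all values of $M_{j-1}$, $M_j$ and $S_j$, the law of $U_j$ is now pointwise at most $e^\sigma\pi$. Its relative entropy with respect to $\pi$ is therefore at most $\sigma$. So for fixed states, the map $S_j\mapsto U_j$ has capacity at most $\sigma$.

*Second change.* In Step 2, replace $a_j$ by $\bar a_j(\cdot\mid m)=\mathbb E_{S\sim\nu}\,a_j(\cdot\mid m,S)$.

To bound the effect, fix the incoming state $m$ and let $S_j\sim\nu$. The list $(B_1,\dots,B_L)$ has independent entries and is independent of $i_j$. It also determines $M_j$. Hence
$$I(S_j;M_j)\le I(S_j;M_j\mid i_j)=\frac1L\sum_{i=1}^L I(B_i;M_j)\le\frac sL .$$
By Pinsker's inequality,
$$\mathbb E_{S\sim\nu}\,\mathrm{TV}\big(a_j(\cdot\mid m,S),\,\bar a_j(\cdot\mid m)\big)\le\sqrt{s/L}.$$

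Make the replacements in the order $j=1,\dots,P$. When $a_j$ is replaced, $M_{j-1}$ is already independent of the inputs, so this bound applies. The total change is at most $P\sqrt{s/L}=0.01$.

After both changes, the advantage is at least $0.2-0.04$. The states are now independent of the inputs, and have the same law under $\mu_0$ and $\mu_1$. Fix states that preserve the advantage, and take $U_1,\dots,U_P$ as the messages. ∎

### D.3 Replacing One Slot at a Time

**Lemma D.4.** *For any channels of capacity at most $\sigma\le K$, the joint laws of the messages under $\mu_0$ and $\mu_1$ have total variation distance at most*
$$\tfrac43\,NP^3(\sigma/K)^{1+2\theta/3}.$$

*Proof.* Change the slots from type $0$ to type $1$, one at a time. Consider one change, and condition on all the points of the other $N-1$ slots.

Let $q_j(x)$ be the law of player $j$'s message when her point in the remaining slot is $x$. This law averages over her private points and her channel. Define
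$$\bar q_j=\mathbb E_x\,q_j(x),\qquad e_j(x)=q_j(x)-\bar q_j,\qquad\psi_j(x)=\|e_j(x)\|_1\in[0,2],$$
where the expectation is over a uniform $x$.

A uniform $x$ and the $K$ private points are independent and identically distributed. The channel treats them symmetrically, because it sees only a multiset. By superadditivity of mutual information over independent inputs, the message carries at most $\sigma/(K+1)$ nats about $x$. Pinsker's inequality gives
$$\mathbb E\psi_j^2\le2\sigma/K.\tag{4}$$
This holds for every value of the conditioning.

Given the slot's points $x_1,\dots,x_P$, the messages have law
$$\bigotimes_j\big(\bar q_j+e_j(x_j)\big).$$
Expand this product. A term with at most two factors $e_j$ depends on at most two of the points. Its expectation is therefore the same in both types.

Group the remaining terms by the first three indices $j_1<j_2<j_3$ that carry a factor $e_j$. Each group sums to a single tensor product, whose factors are:

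- $e_j(x_j)$ at those three indices;
- $\bar q_j$ at the other indices below $j_3$;
- $q_j(x_j)$ at the indices above $j_3$.

The $\ell_1$ norm of this product is $\prod_{k=1}^3\psi_{j_k}(x_{j_k})$.

In either type, the points are independent given their centers, and each center is uniform. Put $\rho=1-\theta$ and $q=3-2\theta$. Then $q\ge2$ and $\rho^2\le(q-1)/2$. By Hölder's inequality and hypercontractivity,
$$\mathbb E\prod_{k=1}^3\psi_{j_k}(x_{j_k})=\mathbb E\prod_{k=1}^3\mathsf T_\rho\psi_{j_k}(z_{j_k})\le\prod_{k=1}^3\|\mathsf T_\rho\psi_{j_k}\|_{L^3}\le\prod_{k=1}^3\|\psi_{j_k}\|_{L^q}.$$

Since $\psi_j/2\in[0,1]$ and $q\ge2$, inequality (4) gives $\|\psi_j\|_{L^q}\le2(\sigma/K)^{1/q}$. Also $3/q\ge1+2\theta/3$. So the product is at most $8(\sigma/K)^{1+2\theta/3}$.

Sum over the at most $P^3/6$ triples and the two types, and halve to pass from $\ell_1$ distance to total variation. One change thus costs at most $\frac43P^3(\sigma/K)^{1+2\theta/3}$. There are $N$ changes. ∎

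*Proof of Theorem D.1.* Suppose an algorithm uses $s$ bits, with $1\le s<n^{\theta/2}/(12T^7)$. Then $L\le n$, so Lemma D.3 applies with streams of length at most $2n^2$.

If $\sigma\le K$, then Lemmas D.3 and D.4, with $N=KT$ and $P=T^2$, give
$$0.15\le\tfrac43\,T^7\sigma^{1+2\theta/3}K^{-2\theta/3}.$$
Since $\sigma\ge1$ and $1+2\theta/3\le4/3$, this implies $\sigma\ge K^{\theta/2}/(6T^6)$. The same inequality is immediate if $\sigma>K$.

Finally, $\sigma=\ln(100T^2)+s\ln2\le sT$, and $K^{\theta/2}\ge(n/(3T^3))^{\theta/2}\ge n^{\theta/2}/2$. Hence $s\ge n^{\theta/2}/(12T^7)$, a contradiction. ∎
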